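\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ls}{\lesssim}
\newcommand{\lra}[1]{\langle#1\rangle}

\title{On Blowup along Curves in Nonlinear Heat Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every real-analytic Jordan curve in the plane, and in particular every ellipse, is the blowup set of a positive solution of $\p_tu=\Delta u+u^2$ with zero boundary values on a suitable domain, and we find the blowup profile. The same holds for hypersurfaces of revolution generated by such curves.
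\end{abstract}

\section{Introduction}

This paper concerns the set on which solutions of the Dirichlet problem
\begin{equation}\label{NLH}
\p_tu=\Delta u+u^2\ \text{ in }\Omega,\qquad u=0\ \text{ on }\p\Omega,
\end{equation}
become singular. Here $\Omega\subset\R^d$, $d\ge2$, is a bounded domain. We place the blowup time at $t=0$. The \emph{blowup set} consists of the points of $\overline\Omega$ in no neighbourhood of which $u$ stays bounded as $t\uparrow0$. There are two basic questions about it:
\begin{enumerate}
\item What restrictions does the equation impose on this set?
\item Which sets actually occur?
\end{enumerate}
We address the second. To our knowledge, all known blowup sets of positive dimension come from a continuous symmetry, and it was not known whether a solution can blow up on a noncircular ellipse.

Two features of \eqref{NLH} shape our result.
\begin{itemize}
\item The scaling $u\mapsto\eps^2u(\eps\,\cdot,\eps^2\,\cdot)$ turns a thin neighbourhood of a curve into an almost flat strip. There a one-dimensional blowup solution is an almost solution.
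\item A one-dimensional solution has two instabilities, which shift the blowup time and the blowup point. Along a curve they become two arbitrary functions. Initial data are badly suited to removing them, since diffusion damps the tangential frequency $k$ by $e^{-k^2t}$. A displacement of the boundary, at distance $\ell$ from the curve, is damped only by about $e^{-|k|\ell}$.
\end{itemize}
We therefore take the two boundary curves of an annulus as parameters, and let the equation determine them.

Call $\Gamma\subset\R^d$ \emph{admissible} if either $d=2$ and $\Gamma=\Gamma_0$ is a regular real-analytic Jordan curve in $\C=\R^2$, or $d\ge3$ and $\Gamma=\{(\xi_1,\xi'):\xi_1+i|\xi'|\in\Gamma_0\}$ for such a curve $\Gamma_0$ in the open upper half-plane.

\begin{thm}\label{main}
Let $\Gamma$ be admissible and let $r(\xi):=\operatorname{dist}(\xi,\Gamma)$. Every neighbourhood of $\Gamma$ contains a bounded domain $\Omega\supset\Gamma$, with real-analytic boundary, in which \eqref{NLH} has a positive classical solution $u$, defined and increasing for $-\infty<t<0$, with the following properties.
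\begin{enumerate}
\item[(1)] The blowup set of $u$ is exactly $\Gamma$.
\item[(2)] As $t\uparrow0$,
\[
\sup_{\xi\in\Omega}\Big|\,|t|\,u(\xi,t)-\Big(1+\frac{r(\xi)^2}{8|t|\,|\log|t||}\Big)^{-1}\Big|\to0 .
\]
\item[(3)] The limit $u(\xi,0)$ exists for $\xi\notin\Gamma$, and $u(\xi,0)\sim16\,r^{-2}|\log r|$ as $r=r(\xi)\to0$.
\end{enumerate}
\end{thm}

\noindent\textbf{Remarks.} 1) The curve need not be symmetric, convex or close to a circle. The theorem covers all ellipses in $\R^2$ and all embedded round tori in $\R^3$. Since $u$ exists for all $t<0$, the function $u(\cdot,-T)$ is an initial datum with any prescribed blowup time $T$.

2) The domain is constructed together with the solution. We do not settle the corresponding question for a domain given in advance, or for $\Omega=\R^d$. We treat only the quadratic nonlinearity.

\medskip
We now recall earlier work. In one dimension blowup points are isolated \cite{CM}. For subcritical powers, Vel\'azquez \cite{V} bounded the $(d-1)$-dimensional measure of the blowup set. Zaag \cite{Z1,Z3} and Ghoul, Nguyen and Zaag \cite{GNZ} proved that the set is a $C^2$ manifold under continuity and nondegeneracy assumptions. Merle and Zaag \cite{MZ2} found constraints at degenerate non-isolated points.

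The construction problem is raised in \cite{Z1}, in the setting of the whole space. As recalled in \cite{MZ2}, the known examples are finite sets \cite{Me} and unions of concentric spheres, the latter going back to \cite{GK}. Radial solutions blowing up on a sphere with prescribed profiles were constructed in \cite{DNZ,Du}. Type II blowup on a circle, in a rotationally symmetric domain, was obtained in \cite{dPMW}. In these works only finitely many instabilities have to be controlled. For nonlinear wave equations one can prescribe analytic blowup surfaces by solving away from the singularity \cite{KL}, which a parabolic equation does not allow. For mean curvature flow, Tsiamis \cite{Ts} prescribes singular sets after perturbing the ambient metric. In Theorem \ref{main} neither the equation nor the boundary condition is perturbed.

Our starting point is the method of Egli, Gang, Kong and Sigal \cite{EGKS} for single-point blowup, which builds on \cite{BK,DGSW} (see also \cite{FK,MZ1}). There the parameters are left for the equation to fix, the three lowest modes are split off, the remainder is measured in $L^\infty$ with the weight $\lra y^{-3}$, and the estimates are closed by majorants. We do this for each tangential frequency, uniformly in the frequency. The use of an exact one-dimensional solution as the profile is due to Zaag \cite{Z2}. Expanding in powers of $e^t$ is the classical parametrization of an unstable manifold \cite{CFL}. For the quadratic heat equation, such orbits and complex time were studied in \cite{Ma,St,JLT}. Reading off blowup from a convolution recursion is in the spirit of \cite{LS}, and we pass from a singularity to Taylor coefficients as in \cite{FO}.

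The proof is organized as follows.
\begin{itemize}
\item \emph{Blowup variables} (Section \ref{sec:BV}). We pass to conformal coordinates around $\Gamma_0$ and seek the solution as a series $\sum_jv_je^{jt}$. The index $j$ plays the role of $1/|t|$. The time derivative becomes multiplication by $j\ge0$, and this makes the conformal factor a bounded perturbation.
\item \emph{A priori estimates} (Section \ref{sec:AP}). We state that two boundary parameters per frequency make the linearized problem solvable in a space of decaying sequences.
\item \emph{Reparametrization} (Sections \ref{sec:RE} and \ref{sec:MT}). We straighten the unknown boundary without loss of tangential analyticity, and deduce Theorem \ref{main}.
\item \emph{Splitting, propagators and majorants} (Sections \ref{sec:LS}--\ref{sec:H}). We prove the estimates stated in Sections \ref{sec:BV} and \ref{sec:AP}. Elementary bounds on the weights are collected in the Appendix.
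\end{itemize}

We write $f\ls g$ if $f\le Cg$ with $C$ independent of the indices, frequencies, points and $\eps$, and $f\approx g$ if $f\ls g\ls f$. We put $\lra y:=(1+y^2)^{1/2}$ and $(f*g)_j:=\sum_{i=0}^jf_{j-i}g_i$. The only result on blowup that we quote is the following (\cite{HV,So}; see \cite[Corollary 2.1]{CS} for this form).

\begin{thm}\label{known}
Let $U\ge0$ be a classical solution of $\p_tU=\p_x^2U+U^2$ on $(-\ell,\ell)$, with zero boundary values, which is even, nonincreasing in $|x|$, and blows up at $t=0$. Then $|t|\,U(\eta\sqrt{|t|\,|\log|t||},t)\to(1+\eta^2/8)^{-1}$ as $t\uparrow0$, uniformly for bounded $\eta$, and $U(x,0)\sim16x^{-2}|\log|x||$ as $x\to0$.
\end{thm}

By monotonicity in $|x|$, the first limit is uniform on the whole interval.

\section{Blowup Variables and the Almost Solution}\label{sec:BV}

Let $\gamma$ be the arclength parametrization of $\Gamma_0$, with period $L$. It extends to a conformal embedding of a strip modulo $L\mathbb Z$. For $d\ge3$ we regard rotationally symmetric functions as functions of $\xi_1+i|\xi'|$. Put $v(s,x,t):=\eps^2u(\gamma(\eps(s+ix)),\eps^2t)$. Then \eqref{NLH} becomes
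\begin{equation}\label{BV}
(1+xJ)(\p_tv-v^2)=\Delta v+B\cdot\nabla v,\qquad s\in\R/(L/\eps)\mathbb Z .
\end{equation}
Here $1+xJ=|\gamma'(\eps(s+ix))|^2$, while $B=0$ for $d=2$ and $B=(d-2)\nabla\log\operatorname{Im}\gamma(\eps(s+ix))$ for $d\ge3$. The function $J$ and the components of $B$ have the form $\eps\,c(\eps s,\eps x)$, with $c$ independent of $\eps$, periodic in its first variable, and analytic near $\R\times\{0\}$.

Let $I:=[-\ell,\ell]$ and let $Q$ be the positive solution of $-Q''=Q^2$, $Q(\pm\ell)=0$. Let $\cH:=-\p_x^2-2Q$, with Dirichlet conditions. Since $\cH Q=-Q^2$, the lowest eigenvalue is negative. We fix $\ell$, by scaling, so that it equals $-1$. Since $\cH Q'=0$ and $-Q'>0$ on $(0,\ell]$, all other eigenvalues are positive. Thus $\cH+\mu$ obeys the maximum principle on $I$ for $\mu>1$, and on subintervals of $[0,\ell]$ for $\mu\ge0$.

Let $U_0:=Q$, let $U_1>0$ be a lowest eigenfunction, and define $U_j$ for $j\ge2$ by $(j+\cH)U_j=\sum_{0<i<j}U_iU_{j-i}$. Then
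\begin{equation}\label{rec}
(j-\p_x^2)U_j=(U*U)_j,\qquad U_j(\pm\ell)=0,\qquad j\ge0 .
\end{equation}
By induction and the maximum principle, $U_j$ is even and positive, and $\beta_j:=-U_j'(\ell)>0$. Differentiating \eqref{rec}, we find in the same way that $U_j'\le0$ on $[0,\ell]$.

Since $\|U_j\|_\infty\ls\sum_{0<i<j}\|U_i\|_\infty\|U_{j-i}\|_\infty$, the series $U(x,t):=\sum_jU_j(x)e^{jt}$ converges for $t\ll0$. It solves $\p_tU=U''+U^2$. The positive quantity $g=\int(U-Q)U_1$ satisfies $g'\ge cg^2$, so the abscissa of convergence is finite. We normalize $U_1$ so that it is $0$. As $\|U_j\|_\infty=U_j(0)$, Pringsheim's theorem shows that $t=0$ is a singular point of $U(0,t)$. Bounded solutions are analytic in time. Hence $U$ blows up at $t=0$, and Theorem \ref{known} applies to it.

The blowup variables attached to the index $j$ are
\[
b_j:=\frac1{\log(j+3)},\qquad y=y_j:=\sqrt j\,x,\qquad z=z_j:=b_j\lra{y_j}^2,\qquad p_j:=y_j^2-2 .
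\]
The next proposition is proved in Section \ref{sec:U}.

\begin{prop}\label{prop:U}
Uniformly on $I$, for every $r>0$,
\begin{gather}
U_j+(j+1)^{-1/2}|U_j'|+(j+1)^{-1}|U_j''|\le C_r(1+z)^{-r},\label{U1}\\
|U_j-1|\ls\min(z,1),\qquad U_j-1=-\tfrac18b_jp_j+o(b_j)\lra y^3\quad(j\to\infty).\label{U2}
\end{gather}
In particular $\|U_j\|_\infty=1+O(b_j)$.
\end{prop}

\section{A priori Estimates}\label{sec:AP}

At the tangential frequency $k\in\R$, the linearization of the flat equation around $U$ is
\[
(\cL_kw)_j:=(j+k^2-\p_x^2)w_j-2(U*w)_j .
\]
Translation and scaling invariance give
\begin{equation}\label{sym}
\cL_0U'=0,\qquad\cL_0(jU_j)=0,\qquad\cL_0(2U+xU')=(-2jU_j).
\end{equation}
Put $\ka=\ka_k:=|k|+3$, $n:=\ka^2/\log\ka$ and $\phi:=\cosh kx$. Note that $\ka\le n\le\ka^2$. We introduce the weights
\begin{gather*}
\theta_j:=\big[(j+1)^{-3/2}+(n(j+1))^{-1/2}\big](1+j/n)^{-2},\qquad
\sigma_j:=\min(1,b_j\log\ka)^{3/2},\qquad \nu_j:=\ka^2n^{-2}\sigma_j,\\
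V_j:=n^{-2}\sigma_j\min(j,\ka^2\lra y^2),\qquad W_j:=\theta_j+V_j(1+z)^{-4},\\
F_j:=(W^0*W)_j+(j|x|+\sqrt j+\ka)W_j .
\end{gather*}
A superscript, as in $W^k$ or $F^k$, displays the frequency. The weight $W$ describes three regimes. For $j\le n$ a perturbation does not yet feel the singularity. For $n\le j\le\ka^2$ it grows like the unstable mode $jU_j$. For $j\ge\ka^2$ the unstable modes have been cancelled and only the neutral mode $p_j$ remains.

\begin{lemma}\label{lem:W}
The following hold on $I$.
\begin{enumerate}
\item[(a)] There is $m_0\ge1$ such that $W^k_j\ls(\ka_k/\ka_l+\ka_l/\ka_k)^{m_0}W_j^l$, and likewise for $F$.
\item[(b)] $W_j^0\approx(j+1)^{-5/2}+b_j^{1/2}z(1+z)^{-4}$, $\ |x|U_j\ls W^0_j$, and $|xU_j''|+|U_j'|\ls F_j^0$.
\item[(c)] For $|x|\ge\ell/4$: $\ W_j\approx\theta_j$, $\ (U*W)_j\ls\theta_j$, and $F_j\approx(j+\ka)\theta_j\gtrsim\ka F_j^0$.
\item[(d)] For $j\ge n$: $\ (U*W)_j\ls jW_j/(1+z)$, $\ F_j\ls jW_j$, and $F_j\ls j^2n^{-2}(b_j^{1/2}+n/j)$.
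\item[(e)] For $j\ge\ka^2$: $\ jW_j+\sum_{i\le j}W_i\ls j\nu_j\lra y^2$ and $F_j\ls jb_j\nu_j\lra y^3$.
\item[(f)] For all $j$: $\ (U*W)_j+F_j\ls(j+\ka^2)W_j$.
\end{enumerate}
\end{lemma}

The proof is in the Appendix. A \emph{fluctuation} is a sequence $w_j\in C^2(I)$ with $w_j(\pm\ell)=0$. For fluctuations $w$, and sequences $f$ of continuous functions, we define the majorants
\[
M_N(w):=\sup_{j\le N}\Big\|\frac{w_j}{W_j\phi}\Big\|_\infty,\qquad M:=M_\infty,\qquad\|f\|_F:=\sup_j\Big\|\frac{f_j}{F_j\phi}\Big\|_\infty .
\]
Fix a smooth even function $0\le\chi\le1$ with $\chi=0$ on $[-\ell/2,\ell/2]$ and $\chi(\ell)=1$. Displacements of the two boundaries are represented by the sequences
\[
\zeta_j^\pm:=\mp\mathbf 1_{\{\pm x>0\}}\,\chi\,U_j'\,e^{|kx|},\qquad\text{for which}\quad\zeta_j^\pm(\pm\ell)=\beta_je^{|k|\ell}.
\]
By \eqref{sym}, $\cL_k\zeta^+=e^{|k|x}(\chi''U'+2\chi'U''+2|k|(\chi U')')$ for $x>0$. So Lemma \ref{lem:W}(b),(c) give
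\begin{equation}\label{zeta}
\|\cL_k\zeta^\pm\|_F\ls1 .
\end{equation}

The main estimate of the paper is the following. Its proof is completed in Section \ref{sec:H}.

\begin{prop}\label{prop:lin}
For every $k\in\R$ and every $f$ with $\|f\|_F<\infty$, there is a unique pair consisting of a fluctuation $w$ with $M(w)<\infty$ and a vector $h=(h^+,h^-)\in\C^2$ such that
\begin{equation}\label{lin}
\cL_k(w+h^+\zeta^++h^-\zeta^-)=f .
\end{equation}
Moreover, $M(w)+|h|\ls\|f\|_F$.
\end{prop}

We also need bounds on derivatives.

\begin{lemma}\label{lem:der}
Let $M(w)+\|\cL_kw\|_F\le1$ and $A_j:=e^{-|kx|}w_j$. Then $|w_j''|\ls(j+\ka^2)W_j\phi$ and $\ka|w_j|+|w_j'|\ls F_j\phi$ on $I$. For $|x|\ge\ell/2$ we have $\ka|A_j'|+|A_j''|\ls F_j$.
\end{lemma}

\begin{proof}
The first bound follows from the equation and Lemma \ref{lem:W}(f). On intervals of length $\approx(j+\ka^2)^{-1/2}$ the function $W_j\phi$ changes by a bounded factor. So interpolation gives $|w_j'|\ls(\sqrt j+\ka)W_j\phi$. On $[\ell/4,\ell]$, the equation and Lemma \ref{lem:W}(c) give $|A_j''+2|k|A_j'|\ls(j+\ka)\theta_j$. Integrating from $\ell/4$, we find $|A_j'|\ls(e^{-|k|\ell/2}+\ka^{-1})(j+\ka)\theta_j$ for $x\ge\ell/2$. The case $x<0$ is symmetric.
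\end{proof}

\section{Reparametrization of the Domain}\label{sec:RE}

In this section and the next, frequencies range over $(2\pi\eps/L)\mathbb Z$. A family indexed by $k$ is called \emph{real} if its members with indices $k$ and $-k$ are conjugate. Put
\[
e_k:=e^{iks+|kx|},\qquad\rho:=\ell+1,\qquad m:=2m_0,\qquad\omega_k:=\ka_k^me^{\rho|k|}.
\]
For $h=(h_k^+,h_k^-)_k$ let $\|h\|:=\sum_k\ka_k\omega_k|h_k|$, and let $H:=\sum_kh_k^\pm e_k$ for $0<\pm x<\rho$. This function is harmonic. For small real $h$, the relations
\begin{equation}\label{X}
|x|=|X|+\chi(X)H(s,x),\qquad\operatorname{sgn}X=\operatorname{sgn}x,
\end{equation}
define a diffeomorphism $(s,x)\mapsto(s,X)$ from a closed annulus $\overline\Omega_h$ onto $\{X\in I\}$. It is the identity for $|x|\le\ell/2$. The boundary of $\Omega_h$ is given by $|x|=\ell+H(s,x)$ and is analytic.

To a family $a=(a_k(X))_k$ we attach the function
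\[
[a](s,x):=\sum_ka_k(X(s,x))\,e_k(s,x).
\]
The factor $e_k$ is evaluated at the true point $x$, and so stays harmonic. This is what prevents a loss of derivatives. We use three spaces of families of continuous functions. In the last two, each member of the family is a sequence in $j$:
\begin{gather*}
\|a\|_\cC:=\sum_k\omega_k\Big(\sup_I|a_k|+\ka_k^m\sup_{|X|\le\ell/2}|a_k|\Big),\qquad
\|f\|_\cY:=\sum_k\ka_k\omega_k\sup_{j,X}\frac{|f_{k,j}|}{F_j^k},\\
\|A\|_\cX:=\sum_k\ka_k\omega_k\big(M(w_k)+\|\cL_kw_k\|_F\big).
\end{gather*}
Here $w_k:=e^{|kX|}A_k$ is required to be a fluctuation, and its majorants are taken at frequency $k$. We write $\delta_k$ for the family equal to $1$ at $k$ and $0$ elsewhere. The product of two sequences in $j$ means their convolution.

\begin{lemma}\label{lem:star}
For $h$ in a ball of radius independent of $\eps$, there are an operator $T$, of norm at most $1/2$ on $\cC$ and $\cY$, and a uniformly bounded bilinear product
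\[
\star:\quad\cC\times\cC\to\cC,\qquad\cC\times\cY\to\cY,\qquad\cX\times\cX\to\cY .
\]
Both act pointwise in $X$ and are holomorphic in $h$. For real $h$ they preserve real families, and $[Ta]=(|x|-|X|)[a]$, $[a\star f]=[a][f]$. If one factor is supported at $k=0$, then $\star$ is the ordinary product.
\end{lemma}

\begin{proof}
Let $d_{kl}:=|k|+|l|-|k+l|$, so that $e_ke_l=e^{d_{kl}|x|}e_{k+l}$. Let
\[
D(l,r):=\max\Big(1,\ \sup_{j,\,|X|\ge\ell/2}\frac{\ka_rF_j^l}{\ka_lF_j^r}\Big).
\]
If $\ka_{k+l}\le2\ka_l$, then $D(l,k+l)\ls(\ka_l/\ka_{k+l})^{m_0}$ by Lemma \ref{lem:W}(a). Otherwise $\ka_{k+l}\le2\ka_k$, and $D(l,k+l)\ls\ka_l^{m_0}$ by Lemma \ref{lem:W}(a),(c). In both cases
\begin{equation}\label{key}
e^{\rho d_{kl}}\omega_{k+l}D(l,k+l)\ls\omega_k\omega_l .
\end{equation}

Consider matrices $T=(T_{rl}(X))$ with continuous entries vanishing for $|X|\le\ell/2$, and with the norm
\[
\|T\|:=\sup_l\sum_r\|T_{rl}\|_\infty D(l,r)\,\omega_r/\omega_l .
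\]
Since $D$ is submultiplicative, they form a Banach algebra. They act on $\cC$ and $\cY$ with operator norm at most $\|T\|$. We define $T$ by the equation
\begin{equation}\label{T}
T\delta_l=\chi(X)\sum_kh_k^\pm\,e^{d_{kl}(|X|+T)}\delta_{k+l},\qquad\pm=\operatorname{sgn}X .
\end{equation}
By \eqref{key}, the right side is a holomorphic function of $T$ in the unit ball, of norm $\ls\|h\|$. For small $h$ it is therefore a contraction of the ball of radius $1/2$. Its fixed point is holomorphic in $h$.

Now let $h$ be real and fix $(s,x)$, hence $X$. Equation \eqref{T} is also a contraction on matrices with entries frozen at this $X$. Consider the closed set of such matrices satisfying $[T\delta_l]=(|x|-|X|)e_l$ at $(s,x)$ for all $l$. It contains a small multiple of the identity. It is invariant, because for its members the right side of \eqref{T} evaluates to $\chi\sum_kh_k^\pm e_ke_l=(|x|-|X|)e_l$. Hence it contains the fixed point. It follows that
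\[
a\star f:=\sum_{k,l}e^{d_{kl}(|X|+T)}a_kf_l\,\delta_{k+l}
\]
satisfies $[a\star f]=[a][f]$.

The exponential has norm at most $e^{\rho d_{kl}}$. The bound on $\cC\times\cC$ follows from $\ka_{k+l}\le\ka_k\ka_l$. On $\cC\times\cY$ we use \eqref{key} for $|X|\ge\ell/2$. For $|X|\le\ell/2$ we use $F^l\ls\ka_k^{m_0}F^{k+l}$ and $m+1+m_0\le2m$. On $\cX\times\cX$ we may assume $\ka_l\le\ka_k$. Then $\ka_{k+l}\le2\ka_k$ and $W^l*W^k\ls\ka_l^{m_0}F^k\ls\ka_l^{2m_0}F^{k+l}$, which gives the bound. The remaining assertions are clear from the formulas.
\end{proof}

\section{Proof of Main Theorem \ref{main}}\label{sec:MT}

We look for a solution of \eqref{BV} in $\Omega_h$ of the form
\[
v=\sum_jv_je^{jt},\qquad v_j=U_j(X)+[A]_j,\qquad A\in\cX .
\]
It vanishes on $\p\Omega_h$. We first represent the coefficients of the equation in $\cC$. For $x>0$, \eqref{X} and $\Delta H=0$ give
\[
(1+\chi'H)\nabla X=(0,1)-\chi\nabla H,\qquad(1+\chi'H)\Delta X=-\chi''H|\nabla X|^2-2\chi'\nabla X\cdot\nabla H,
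\]
and symmetric formulas hold for $x<0$. Only first derivatives of $H$ occur. By Lemma \ref{lem:star} and a Neumann series, each of the functions
\begin{equation}\label{coef}
\p_sX,\qquad\p_xX-1,\qquad|\nabla X|^2-1,\qquad\Delta X,\qquad x/X-1
\end{equation}
equals $[a]$ for some $a\in\cC$ which vanishes for $|X|\le\ell/2$, is holomorphic in $h$, and has norm $\ls\|h\|$.

Next, $c(\eps s,\eps x)=\sum_kc_k(\eps x)e^{iks}$, where the $c_k$ are holomorphic and $O(e^{-r_1|k|/\eps})$ in a fixed disc, for some $r_1>0$. This function is represented by
\[
\sum_kc_k\big(\pm\eps(|X|+T)\big)\,e^{-|k|(|X|+T)}\delta_k,
\]
which is bounded in $\cC$ for small $\eps$. Thus $J$ and $B$ are represented by elements of norm $O(\eps)$.

With $\hat A:=U\delta_0+A$ and $\pm=\operatorname{sgn}x$ we have
\begin{align*}
\nabla(\hat A_ke_k)&=\big(\hat A_k'\nabla X+(ik,\pm|k|)\hat A_k\big)e_k,\\
\Delta(\hat A_ke_k)&=\big(\hat A_k''|\nabla X|^2+\hat A_k'\Delta X+2\hat A_k'(ik\,\p_sX\pm|k|\,\p_xX)\big)e_k .
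\end{align*}
By \eqref{rec}, the sequence of coefficients of $\p_tv-v^2-\Delta v$ is therefore $[\cF_0(A,h)]$, where $\cF_0$ is the sum of $(e^{-|kX|}\cL_kw_k)_k$, of $-A\star A$, and of $\star$-products of the elements \eqref{coef} with $\hat A_k''$, $\hat A_k'$, $k\hat A_k'$ and $|k|\hat A_k'$. These last factors matter only for $|X|\ge\ell/2$, where Lemmas \ref{lem:der} and \ref{lem:W}(b) bound them in $\cY$.

Similarly, the coefficients of $xJ(\p_tv-v^2)-B\cdot\nabla v$ are $[\cF_1(A,h)]$. Here we write $x=(x/X)X$ and use that, by the same lemmas,
\[
XU''\delta_0,\quad U'\delta_0,\quad(jXA_{k,j}),\quad X\,U*A,\quad X\,A\star A,\quad(kA_k),\quad(A_k'\pm|k|A_k)=(e^{-|kX|}w_k')
\]
are bounded in $\cY$.

Thus $\cF_0$ and $\cF_1$ are holomorphic maps into $\cY$ on a ball of radius independent of $\eps$. On it $\|\cF_0\|_\cY\ls1$ and $\|\cF_1\|_\cY\ls\eps$, and $\cF_0(0,0)=0$. For $x>0$, the terms of $\cF_0(0,h)$ linear in $h$ represent $2U''\p_x(\chi H)+U'\Delta(\chi H)$. Comparing with the formula preceding \eqref{zeta}, we get
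\[
d\cF_0(0,0)(A,h)=\big(e^{-|kX|}\cL_k(w_k+h_k^+\zeta^++h_k^-\zeta^-)\big)_k .
\]
By Proposition \ref{prop:lin} and \eqref{zeta}, this map has an inverse bounded independently of $\eps$. Cauchy's estimates and the contraction principle, applied in the subspace of real families, now give for small $\eps$ a real solution of $\cF_0+\cF_1=0$ with $\|A\|_\cX+\|h\|\ls\eps$.

By Lemma \ref{lem:der}, $\|v_j\|_{C^2(\overline\Omega_h)}\ls j+1$. So $v$ is a classical solution of \eqref{BV} for $t<0$. The functions $v_0$ and $v_1$ vanish on the boundary and are $O(\eps)$-close in $C^1$ to $Q(X)$ and $U_1(X)$, so they are positive. Hence the operator
\[
\cH_\eps:=-(1+xJ)^{-1}(\Delta+B\cdot\nabla)-2v_0,
\]
which satisfies $\cH_\eps v_1=-v_1$, has principal eigenvalue $-1$. From $(j+\cH_\eps)v_j=\sum_{0<i<j}v_iv_{j-i}$ we get $v_j>0$ for all $j$. Thus $v$ is positive and increasing in $t$.

Finally, Lemma \ref{lem:W}(a) gives $|v_j-U_j(X)|\ls\eps W_j^0(X)$. By Lemma \ref{lem:W}(b), $\|W_j^0\|_\infty\to0$, so $|t|\,|v-U(X,t)|\to0$ uniformly as $t\uparrow0$. Also $\sum_j(U_j+W_j^0)(X)$ is bounded away from $X=0$, and $\sum_jW_j^0(X)\ls X^{-2}|\log|X||^{1/2}$ as $X\to0$. Let $\Omega$ be the domain corresponding to $\Omega_h$. It lies within distance $O(\eps)$ of $\Gamma=\{X=0\}$, and $r\sim\eps|X|$ as $X\to0$. Statements (1)--(3) now follow from Theorem \ref{known}. \hfill$\square$

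\section{Splitting of the Fluctuation (Effective Equation)}\label{sec:LS}

Near the blowup point $U_j$ is close to $1$, and the corresponding linear recursion can be solved explicitly. Let $P_j:=j-\p_x^2$ on $\R$ and $R_j:=(P_jP_{j+1}P_{j+2})^{-1}$. For a sequence $w_j\in W^{2,\infty}(\R)$ put
\[
S_j:=\sum_{i<j}w_i,\qquad g_j:=P_jw_j-2S_j,\qquad Z_j:=(P_jP_{j+1})^{-1}S_j,\qquad a_j:=Z_j''(0).
\]
Since $P_jS_{j+1}=P_{j+2}S_j+g_j$, we have
\begin{equation}\label{Z}
Z_{j+1}=Z_j+R_jg_j,\qquad w_j=2P_{j+1}Z_j+P_j^{-1}g_j .
\end{equation}
The numbers $Z_j(0)$ and $Z_j'(0)$ are the unstable coordinates, and $a_j$ is the neutral one. We remove the former by the terminal condition
\begin{equation}\label{term}
Z_N(0)=Z_N'(0)=0 .
\end{equation}
For $N=\infty$ this is understood as a limit. It then holds whenever $\sup_j\|w_j\|_\infty<\infty$.

\begin{lemma}\label{lem:LS}
Let $\ka^2\le j_0\le N\le\infty$ and assume \eqref{term}. Suppose that $|S_{j_0}|\le j_0\gamma_*\lra{y_{j_0}}^3\phi$, and that $|g_j|\le j\gamma_j\lra y^3\phi$ for $j_0\le j\le N$. Then, in this range,
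\begin{gather}
a_{j+1}-a_j=(R_jg_j)''(0)=O(\gamma_j/j),\label{aeq}\\
|w_j-a_jp_j|\ls\Big(\frac{|a_j|}j+\gamma_j+\gamma_*\sqrt{\frac{j_0}j}+\sum_{i=j_0}^N\frac{\gamma_i}i\min\Big(\frac ij,\frac ji\Big)^{1/2}\Big)\lra y^3\phi .\label{rem}
\end{gather}
\end{lemma}

\begin{proof}
The kernel of $P_i^{-1}$ is $(2\sqrt i)^{-1}e^{-\sqrt i|x-x'|}$. We apply the lemma only when $k=0$ or $j_0\ge4\ka^2$, and we assume this from now on. Then $|k|\le\sqrt i/2$, and
\[
|\p_x^rR_ig_i|\ls\gamma_i\,i^{r/2-2}\lra{y_i}^3\phi,\qquad0\le r\le3 .
\]
This proves \eqref{aeq}. The function $Z_{j_0}$ obeys the same bounds, with $i=j_0$ and $\gamma_i/i$ replaced by $\gamma_*$.

Write $Z_j=Z_j(0)+Z_j'(0)x+\frac12a_jx^2+\Pi Z_j$, where $\Pi$ subtracts the Taylor polynomial of degree two. We apply $2P_{j+1}$ to each part. The quadratic part gives $a_jp_j+a_jx^2$. We sum the affine part backwards from $N$, using \eqref{Z} and \eqref{term}. It contributes at most $Cj\sum_{i\ge j}\gamma_ii^{-2}(1+|y_i|)$. We sum $\Pi Z_j$ forwards from $j_0$. Taylor's formula for $|y_i|\le1$, and a term by term estimate for $|y_i|\ge1$, give
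\[
|\Pi R_ig_i|\ls\gamma_ii^{-2}|y_i|^3\phi,\qquad|(\Pi R_ig_i)''|\ls\gamma_ii^{-1}(|y_i|+|y_i|^3)\phi .
\]
Since $y_i=(i/j)^{1/2}y$, these bounds yield \eqref{rem}.
\end{proof}

The quadratic interaction of the neutral mode is given by
\begin{equation}\label{quad}
\Big(R_j\sum_{i<j}p_{j-i}p_i\Big)''(0)=\frac8j+O(j^{-2}).
\end{equation}
Indeed, the sum equals $\frac16(j^3-j)x^4-2j^2x^2+4j$, and on quadratic polynomials
\[
j(j+1)(j+2)R_j=1+\Big(\frac1j+\frac1{j+1}+\frac1{j+2}\Big)\p_x^2 .
\]

To apply Lemma \ref{lem:LS} to functions on $I$ vanishing at $\pm\ell$, we extend them to $\R$ by odd reflection at the endpoints. This commutes with $P_j$, and preserves any bound by an even function increasing in $|x|$.

\section{Proof of Estimates \eqref{U1} and \eqref{U2}}\label{sec:U}

\begin{lemma}\label{lem:gauss}
$\sup_I|U_j-e^{-jb_jx^2/8}|\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
We continue $U$ to complex times. Let $\Sigma:=\{|\arg(-t)|<3\pi/4\}$. Let $\mathcal R$ be the union of the segments joining $-4$ to the points of $\Sigma\cap\{1/2<|t|<2\}$. It lies in the sector $|\arg(t+4)|\le\pi/6$, at a positive distance from $[0,\infty)$.

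For small $\lambda>0$ we compare the solution $\lambda U(\sqrt\lambda x,\lambda t)$, on $\lambda^{-1/2}I$, with $\Phi:=(x^2/(8|\log\lambda|)-t)^{-1}$. After subtraction of its boundary value, which is $o(1)$, the function $\Phi$ solves the equation up to an error $o(1)$, uniformly for $t\in\mathcal R$, as $\lambda\to0$. By Theorem \ref{known} the two functions differ by $o(1)$ at $t=-4$. The Dirichlet heat semigroup is holomorphic and bounded on $L^\infty$ in the sector $|\arg t|\le\pi/4$, uniformly in the length of the interval. So Picard iteration for the difference, along the segments, converges to a holomorphic function of size $o(1)$. The extensions for different $\lambda$ agree by the identity theorem. Thus $U$ is holomorphic for small $t\in\Sigma$, and
\begin{equation}\label{sector}
\sup_I|t|\,\Big|U(x,t)-\Big(\frac{x^2}{8|\log|t||}-t\Big)^{-1}\Big|\to0\qquad(t\to0,\ t\in\Sigma).
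\end{equation}

Next let $0<|\vartheta|\le\pi$. Since $U_0\approx U_1\approx\ell-|x|$, the first two terms of the series give
\[
|U(x,-1+i\vartheta)|\le U(x,-1)-c_\vartheta(\ell-|x|)\le U(x,-1-\delta_\vartheta)
\]
for some $c_\vartheta,\delta_\vartheta>0$. By Kato's inequality, $|U(x,t+i\vartheta)|$ is a subsolution. It is therefore bounded by $U(x,t-\delta_\vartheta)$ for $-1\le t<0$. Local existence in complex time then continues $U$ across the point $i\vartheta$.

We can now deform the contour in $U_j=(2\pi i)^{-1}\int_{-1-i\pi}^{-1+i\pi}Ue^{-jt}dt$. The new contour consists of the arc $|t|=1/j$, $|\arg(-t)|\le2\pi/3$, the rays $\arg t=\pm\pi/3$ up to a small fixed real part $\delta$, and two vertical segments. The segments contribute $O(e^{-\delta j})$. On the rest we rescale $t$ by $j$, and use \eqref{sector} and dominated convergence. Up to a uniform error $o(1)$, we obtain the residue $e^{-jb_jx^2/8}$.
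\end{proof}

\noindent\textbf{Proof of \eqref{U1}.} Let $K_N:=\max_{j\le N}\|(1+z)^rU_j\|_\infty$. By Lemma \ref{lem:gauss}, $\sum_{i\le j}U_i\ls j(\epsilon_j+(1+z)^{-1})$ with $\epsilon_j\to0$. Hence, for $1\le j\le N$,
\[
(U*U)_j\le2\sum_{i\le j/2}U_iU_{j-i}\le C_rK_N\,j\,(1+z)^{-r}\big(\epsilon_j+(1+z)^{-1}\big).
\]
By \eqref{rec} and the kernel of $P_j^{-1}$, the same bound, without the factor $j$, holds for $U_j$. Large $z$ forces large $j$. So $(1+z)^rU_j\le K_N/2$ when $z$ exceeds a constant depending only on $r$. For smaller $z$ we use that the $U_j$ are uniformly bounded. Thus $K_N\le C_r$. The bounds on $U_j''$ and $U_j'$ follow from \eqref{rec} and interpolation. \hfill$\square$

\medskip\noindent\textbf{Proof of \eqref{U2}.} Let $E_j:=U_j-1$, with $U_j$ extended by reflection. Put
\[
K_j:=\sup_I\lra y^{-2}|E_j|,\qquad\alpha_j:=\max_{i\ge1}\,(K_i+b_i)\min(i/j,j/i)^{1/8}.
\]
By Lemma \ref{lem:gauss}, $|E_j|\le\epsilon_j+z$ on $I$, with $\epsilon_j\to0$. So $\alpha_j\to0$. Also $\alpha_i\le\alpha_j\max(i/j,j/i)^{1/8}$.

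We apply Lemma \ref{lem:LS} to $E$, with $k=0$, $j_0=9$ and $N=\infty$. On $I$ we have $g_j=(E*E)_j+2E_j+1$, and outside $I$ we have $|g_j|\ls j$. Since $|E_i|\ls(\alpha_i\lra{y_i}^2)^{3/4}$, we may take $\gamma_j=C\alpha_j^{3/2}$. The $a_j$ are bounded, so
\begin{equation}\label{Eexp}
E_j=a_jp_j+O(\alpha_j^{3/2}\lra y^3),\qquad|a_{j+1}-a_j|\ls\alpha_j^{3/2}/j .
\end{equation}
In particular $|a_j|\ls\alpha_j$.

Use \eqref{Eexp} where $\alpha_j\lra y^2\le\epsilon_j^{1/2}$, and $|E_j|\le\epsilon_j+z$ elsewhere. This gives $K_j\le2|a_j|+b_j+o(\alpha_j)$. Let $i$ attain the maximum defining $\alpha_j$. Then $i\to\infty$ with $j$, because $\alpha_j\ge b_j$. Summing the increments in \eqref{Eexp} gives $|a_i-a_j|\le o(\alpha_j)\max(i/j,j/i)^{1/8}$. Inserting the bound for $K_i$, we obtain
\[
\alpha_j\ls|a_j|+b_j .
\]

Suppose that $a_j=o(b_j)$ along a subsequence. Evaluating \eqref{Eexp} at $b_jy^2=\delta$ and using Lemma \ref{lem:gauss}, we get $1-e^{-\delta/8}\le C\delta^{3/2}$. This is false for small $\delta$. Hence $|a_j|\approx\alpha_j$ for large $j$.

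By \eqref{Eexp}, $a_i/a_j\to1$ uniformly for $\delta j\le i\le j$. The terms of $(E*E)_j$ with an index below $\delta j$ contribute $O(\delta^{7/8}ja_j^2\lra y^4)$. Therefore $g_j=a_j^2\sum_{i<j}p_{j-i}p_i+o(ja_j^2)\lra y^6$. By \eqref{aeq} and \eqref{quad},
\[
a_{j+1}-a_j=(8+o(1))\,a_j^2/j .
\]
Thus $1/a_j\sim-8\log j$ and $\alpha_j\ls b_j$. Together with \eqref{Eexp}, this proves \eqref{U2}. \hfill$\square$

\section{Estimate of the Propagators}\label{sec:PR}

From now on all functions may be taken real. Let $G_jg:=\phi^{-1}(j+k^2-\p_x^2)^{-1}(\phi g)$, with Dirichlet conditions on $I$. If a fluctuation satisfies $\cL_kw=f$, then
\begin{equation}\label{duh}
|w_j|/\phi\le G_j\big(2(U*|w|)_j/\phi+\|f\|_FF_j\big).
\end{equation}

\begin{lemma}\label{lem:G}
The kernel of $G_j$ is nonnegative and $\ls1/\ka$, and $jG_j1\le1$. For $j\ge\ka^2$ the kernel is at most $j^{-1/2}e^{-\sqrt j|x-x'|/3}$. For $j\ge n$, and $g=W_j$ or $g=W_j/(1+z)$, we have $jG_jg\ls g$.
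\end{lemma}

\begin{proof}
The bound on $G_j1$ follows from $(j+k^2-\p_x^2)\phi=j\phi$. With $\mu=\sqrt{j+k^2}$, the kernel is at most
\[
(2\mu)^{-1}e^{-\mu|x-x'|}\phi(x')/\phi(x)\le(2\mu)^{-1}e^{-(\mu-|k|)|x-x'|}.
\]
For $|k|\le1$ it is also bounded by a constant. This gives the kernel bounds.

Both choices of $g$ satisfy $g(x')\ls g(x)\lra{\sqrt j(x-x')}^{12}$, which settles the case $j\ge\ka^2$. For $j\le\ka^2$ the function $g$ is nonincreasing in $|x|$. So the region $|x'|\ge|x|$ contributes at most $g(x)/j$. In the region $|x'|\le|x|$ we use $\phi(x')\le\phi(x)$ and $\mu\ge\sqrt j$.
\end{proof}

\begin{lemma}\label{lem:fwd}
Let $|k|$ be large, and let a fluctuation satisfy $(\cL_kw)_j=f_j$ for $j\le N$. Then, for $j\le N$,
\[
m_j:=\|w_j/\phi\|_\infty\ls\|f\|_F\Big(\theta_j+jn^{-2}(1+j/n)^{C/\sqrt{\log\ka}}\Big).
\]
\end{lemma}

\begin{proof}
Let $\|f\|_F\le1$ and $\Sigma_j:=\sum_{i\le j}m_i$. First let $j\le n$. Then $W_j\approx\theta_j$. With $q_j:=(n(j+1))^{-1/2}$,
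\[
\|U_j\|_{L^1}+\|W_j^0\|_{L^1}\ls(b_j(j+1))^{-1/2}\ls\ka q_j .
\]
So \eqref{duh} and Lemma \ref{lem:G} give $m\ls\theta+q*\theta+q*m$. In this range $q*q\ls1/n\ls\theta$ and $q*\theta\ls\theta$. Iterating once, we get $m_j\ls\theta_j+\Sigma_j/n$. Since $\sum_j\theta_j\ls1$ and $n$ is large, Gronwall's inequality gives $\Sigma_j\ls1$. Hence $m_j\ls\theta_j$.

Now let $j>n$, and put $\Xi_j:=jn^{-2}(b_j^{1/2}+n/j)$. By \eqref{duh}, Proposition \ref{prop:U} and Lemma \ref{lem:W}(d),
\[
m_j\le\frac2j\sum_{i\le j}(1+Cb_{j-i})m_i+C\Xi_j .
\]
In particular $m_i\ls\Sigma_j/j+\Xi_j$ for $j/2\le i\le j$. We use this bound for the terms $b_{j-i}m_i$ with $j-i\le\sqrt j$, and $b_{j-i}\ls b_j$ for the others. The result is
\[
m_j=\Sigma_j-\Sigma_{j-1}\le(2+Cb_j)\Sigma_j/j+C\Xi_j .
\]
Thus $s_j:=n^2\Sigma_j/(j(j-1))$ satisfies $s_j\le s_{j-1}+Cb_j^{1/2}(1+s_j)/j+Cn/j^2$. Since $b_j\le1/\log\ka$, we conclude that $s_j\ls(j/n)^{C/\sqrt{\log\ka}}$, and the lemma follows.
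\end{proof}

\section{Estimate of $M_N$}\label{sec:M}

\begin{prop}\label{prop:M}
Let $2\le N\le\infty$. Let a fluctuation satisfy $(\cL_kw)_j=f_j$ for $j\le N$, the terminal condition \eqref{term}, and $M_N(w)<\infty$. Then
\[
M_N(w)\ls\|f\|_F+\|w_0/\phi\|_\infty+\|w_1/\phi\|_\infty .
\]
\end{prop}

\begin{proof}
Otherwise there is a sequence of data $(k,N,w,f)$ with $M_N(w)=1$ along which the right side tends to zero. We may assume that $k$ is bounded or that $|k|\to\infty$. Below, $o(1)$ refers to this sequence and is uniform in $j\le N$ and $x$.

\emph{Step 1: small $j$.} For every fixed $K$,
\begin{equation}\label{early}
|w_j|\le o(1)(\theta_j+jn^{-2})\phi\qquad\text{for }j\le K\ka^2\log\ka .
\end{equation}
If $|k|\to\infty$, this is Lemma \ref{lem:fwd}. If $k$ is bounded, only boundedly many $j$ are involved, and we invert $j+k^2+\cH$ for $j\ge2$.

If $z\le K$ and $j\le\ka^2\lra y^2$, then $jb_j\le K\ka^2$. Hence $j\le C_K\ka^2\log\ka$ and $W_j\ge c_K(\theta_j+jn^{-2})$. Therefore
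\begin{equation}\label{early2}
w_j=o(W_j\phi)\qquad\text{where }z\le K,\quad j\le\ka^2\lra y^2 .
\end{equation}
By \eqref{early} and a diagonal argument, we can choose $j_0$ with $j_0/\ka^2\to\infty$ so slowly that
\begin{equation}\label{early3}
|w_j|\le o(1)\,(\ka^2/j_0)\,(\theta_j+\ka^2n^{-2})\,\phi\qquad\text{for }j\le j_0 .
\end{equation}
In particular $w_j=o(\nu_j\phi)$ for $\ka^2\le j\le j_0$, since $\sigma_j\gtrsim\ka^2/j$. If $N\le j_0$, Steps 2--4 are void.

\emph{Step 2: the stable part.} In Lemma \ref{lem:LS} we have
\[
g_j=f_j+(2Q-k^2)w_j+2\sum_{i<j}E_{j-i}w_i,\qquad E_j=U_j-1 .
\]
By \eqref{U2}, $|E_i|\ls b_i^{1/2}\lra{y_i}$. So Lemma \ref{lem:W}(e) and \eqref{early3} allow us to take
\[
\gamma_j=C\nu_j(b_j^{1/2}+\ka^2/j),\qquad\gamma_*=o(1)\,\ka^4n^{-2}/j_0 .
\]
They also give $|a_j|\ls\nu_j$ for $j\ge j_0$, and $a_{j_0}=o(\nu_{j_0})$.

For $j\ge j_0$, $\nu_j$ is a constant multiple of $b_j^{3/2}$. So the terms $\nu_ib_i^{1/2}$ contribute $O(\nu_jb_j^{1/2})$ to the bracket in \eqref{rem}. The terms $\nu_i\ka^2/i$ and $\gamma_*$ contribute $o(1)\ka^3n^{-2}j^{-1/2}$. Now $\sigma_j\approx1$ for $j\le\ka^4$, while $\ka j^{-1/2}\le j^{-1/4}\ls\sigma_jb_j^{1/2}$ for $j\ge\ka^4$. Hence
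\begin{equation}\label{stable}
|w_j-a_jp_j|\ls\nu_j\big(b_j^{1/2}+o(1)\ka j^{-1/2}\big)\lra y^3\phi,\qquad j\ge j_0 .
\end{equation}

\emph{Step 3: the neutral part.} We claim that, for $j\ge j_0$,
\[
\sum_{i<j}E_{j-i}w_i=-\tfrac18b_ja_j\sum_{i<j}p_{j-i}p_i+o(jb_j\nu_j)\lra y^6\phi .
\]
Both main terms are $O(jb_j\nu_j\lra y^4\phi)$, so the claim for the reflected left side is immediate outside $I$. On $I$, fix a small $\delta>0$. By \eqref{U2} and Lemma \ref{lem:W}(e), the indices $i\le\delta j$ and $i\ge(1-\delta)j$ contribute $O(\delta jb_j\nu_j\lra y^4\phi)$ to either side. For the other indices, the expansion \eqref{U2} applies to $E_{j-i}$, and
\[
w_i=a_jp_i+o(\nu_j)\lra y^3\phi .
\]
For $i\ge j_0$ this follows from \eqref{stable} and \eqref{aeq}. For $i<j_0$ we have $j\le j_0/\delta$, and both $w_i/\phi$ and $a_j$ are $o(\nu_j)$. This proves the claim.

By \eqref{aeq}, \eqref{quad} and the bound on $F_j$ in Lemma \ref{lem:W}(e),
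\[
a_{j+1}-a_j=-2b_ja_j/j+o(b_j\nu_j/j)+O(\ka^2\nu_j/j^2).
\]
Since $\nu_j/\nu_{j+1}=1+(\frac32+o(1))b_j/j$, the bounded sequence $\tilde a_j:=a_j/\nu_j$ obeys
\[
\tilde a_{j+1}=\Big(1-\frac{b_j}{2j}\Big)\tilde a_j+o(b_j/j)+O(\ka^2/j^2).
\]
As $\tilde a_{j_0}=o(1)$ and $\ka^2/j_0=o(1)$, we conclude that $a_j=o(\nu_j)$.

\emph{Step 4: bounded $z$.} Let $\Lambda_j:=\nu_j\lra y^2$. There is $\epsilon=o(1)$ such that
\[
|w_j|\le(\epsilon+C_0z^{1/2})\Lambda_j\phi\qquad\text{for }j\ge j_0,\ x\in I .
\]
For $j\ge\ka^2\lra y^2$ this follows from Steps 2 and 3. Elsewhere it follows from \eqref{early2} if $z\le1$, and from $M_N(w)=1$ if $z\ge1$.

Fix $\delta>0$. Let $D$ be the least number $\ge C_0\delta^{1/4}$ such that $|w_j|\le(\epsilon+Dz^{1/4})\Lambda_j\phi$ for all $j\ge j_0$ and $x\in I$. It is bounded, and the inequality holds automatically where $z\le\delta$. We insert it into \eqref{duh}. The source, the terms with $\epsilon$ and the indices $i<j_0$ contribute $o(\Lambda_j)$. Since $\|U_i\|_\infty\to1$ and $\int_0^1t^{5/4}dt=4/9$,
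\[
2\sum_{i=j_0}^jU_{j-i}\,z_i^{1/4}\Lambda_i\le j\nu_jb_j^{1/4}\Big(\big(\tfrac89+o(1)\big)|y|^{5/2}+C\lra y\Big).
\]
By Lemma \ref{lem:G}, $jG_j|y|^{5/2}\le|y|^{5/2}+C\lra y^{3/2}$. Where $z\ge\delta$ we have $|y|\to\infty$, because $b_j\le b_{j_0}=o(1)$. So there $|w_j|\le(\frac89D+o(1))z^{1/4}\Lambda_j\phi$. Minimality of $D$ gives $\limsup D\le C_0\delta^{1/4}$, and $\delta$ is arbitrary.

\emph{Step 5: conclusion.} Where $z\le K$ and $j\ge\ka^2\lra y^2$ we have $W_j\ge c_K\nu_j\lra y^2$. So Step 4, \eqref{early2} and \eqref{early3} show that $w_j=o(W_j\phi)$ on $\{z\le K\}$, for every fixed $K$. By \eqref{early}, the same holds on all of $I$ for $j\le n$. For $j\ge n$, \eqref{duh} and Lemmas \ref{lem:W}(d) and \ref{lem:G} give
\[
|w_j|\ls\big((1+z)^{-1}+o(1)\big)W_j\phi .
\]
Taking $K$ large, we find that eventually $M_N(w)\le1/2$, a contradiction.
\end{proof}

\section{Estimate of $h$ (Proof of Proposition \ref{prop:lin})}\label{sec:H}

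It remains to show that a displacement of the boundary does excite the unstable modes, at every frequency. For a sequence $\psi$ we write $\psi(x,t):=\sum_j\psi_j(x)e^{jt}$. If $\cL_k\psi=0$ and $\psi_j$ grows at most polynomially, then $\p_t\psi=\psi''-k^2\psi+2U\psi$ for $t<0$.

\begin{lemma}\label{lem:high}
Let $|k|$ be large and let $\varphi$ be $\cosh kx$ or $\sinh|k|x$. Let $\psi$ solve $\cL_k\psi=0$, $\psi_j(\pm\ell)=\beta_j\varphi(\pm\ell)$. Then
\[
\psi(\sqrt\tau,-\tau)\gtrsim(n\tau)^{-2}\varphi(\sqrt\tau)\qquad\text{for }(n\ka)^{-1}\le\tau\le n^{-1}.
\]
\end{lemma}

\begin{proof}
The $\psi_j$ have the parity of $\varphi$. They grow at most polynomially, by \eqref{zeta} and Lemma \ref{lem:fwd}. On $[0,\ell]$ the maximum principle gives $\psi_j\ge0$ and $\psi_0\ge\beta_0\varphi$. Let $\tau=-t\le1/n$ and $b:=1/\log\ka$. Summing the inequalities $U_j\ge1-Cz_j$, we get
\[
U(x,t)\ge\tau^{-1}-C_1b\,(\tau^{-1}+x^2\tau^{-2}).
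\]
Put $\underline\psi:=\beta_0\varphi\,(n\tau)^{-2}e^{-\Theta}$, where
\[
\Theta:=4C_1b\Big(\frac{x^2}\tau+8k^2\Big(\frac1n-\tau\Big)+7\log\frac1{n\tau}\Big).
\]
Since $\varphi'/\varphi\le|k|+1/x$, the function $\underline\psi$ is a subsolution on $(0,\ell)$ provided
\[
\p_t\Theta\ge\Theta''+2(|k|+1/x)\Theta'+2C_1b\,(\tau^{-1}+x^2\tau^{-2}).
\]
The difference of the two sides is $2C_1b\,[(x/\tau-4|k|)^2+1/\tau]\ge0$.

We have $\underline\psi\le\beta_0\varphi\le\psi$ at $\tau=1/n$, and also at $x=\ell$ because $bn$ is large. At $x=0$ both functions satisfy the same Neumann or Dirichlet condition. Hence $\psi\ge\underline\psi$. Finally, $\Theta\ls1$ at $x=\sqrt\tau$ in the stated range, since $bk^2\le n$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $k\in\R$, $\cL_k\psi=0$, $\psi_j(\pm\ell)=c^\pm\beta_j$ and $\|\psi_j\|_\infty\to0$. Then $\psi=0$.
\end{lemma}

\begin{proof}
We have $\psi(x,t)=o(1/|t|)$ uniformly. We treat the odd and even parts separately, and assume $\psi_j(\ell)=c\beta_j$ with $c\ge0$.

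Let $\psi$ be odd. If $c=0$, then $\psi_j=0$ by induction. If $c>0$, then all $\psi_j$ are positive on $(0,\ell]$, and $\psi_0'(0)>0$. The functions $e^{k^2t}\psi$ and $-\p_xU$ solve the same linear equation. Comparison on $(0,\ell)\times[-1,0)$ gives $\psi\ge-c'\p_xU$ with $c'>0$. Integrating in $x$, we get $U(0,t)=o(1/|t|)$, which is false.

Let $\psi\ne0$ be even. If $c=0$, its first nonzero term $\psi_i$ lies in the kernel of $i+k^2+\cH$. So $i+k^2=1$, and we may assume $\psi_i=U_1$. All later terms are then positive. If $c>0$ and $k^2>1$, all terms are positive. In both cases comparison gives $\psi\ge c'\p_tU$ for $-1\le t<0$. This is false, since $\p_tU(0,t)\sim t^{-2}$. If $c>0$ and $k^2=1$, integrating $(1+\cH)\psi_0=0$ against $U_1$ gives a contradiction.

There remains the case $c>0$, $k^2<1$. Normalize $c=\ell$. Then $\hat\psi:=-\psi-2U-xU'$ vanishes at $\pm\ell$, and by \eqref{sym}
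\[
(\cL_k\hat\psi)_j=2(j-k^2)U_j-k^2xU_j'\ge2(1-k^2)jU_j\qquad(j\ge1).
\]
We show below that $\hat\psi_0\ge0$. If $k=0$, we then have $(1+\cH)\hat\psi_1>0$, which is impossible by orthogonality to $U_1$. If $k\ne0$, then $\cL_k(jU_j)=(k^2jU_j)$, and induction gives $\hat\psi_j\ge2(1-k^2)k^{-2}jU_j$. This contradicts the boundedness of $\hat\psi_j(0)$.

To prove that $\hat\psi_0\ge0$, let $-1=\lambda_1<\lambda_2<\cdots$ be the eigenvalues of $\cH$ on even functions. From $Q'^2=\frac23(Q(0)^3-Q^3)$ we obtain
\[
\ell^2Q(0)=\frac32\Big(\int_0^1\frac{dt}{\sqrt{1-t^3}}\Big)^2\le\frac{3\pi^2}8,\qquad\text{so}\qquad\lambda_i\ge\frac{\pi^2}{4\ell^2}\big((2i-1)^2-3\big).
\]
For $i=1$ this gives $\pi^2/(4\ell^2)\ge1/2$. Hence $\lambda_i\ge i(i-1)$ for $i\ge2$, and $\sum_{i\ge2}\lambda_i^{-1}\le1$.

Let $Y_\mu$ solve $-Y''-2QY+\mu Y=0$, $Y(0)=1$, $Y'(0)=0$. The function $\mu\mapsto Y_\mu(\ell)$ is entire of order $1/2$, with simple zeros $-\lambda_i$. By Hadamard's factorization,
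\[
\p_\mu\log|Y_\mu(\ell)|=\sum_i(\mu+\lambda_i)^{-1}\le0\qquad\text{for }0\le\mu<1 .
\]
Put $\eta_\mu:=-\ell\beta_0Y_\mu/Y_\mu(\ell)$ and take $\mu=k^2$. Then $\eta_0=2Q+xQ'$, $\hat\psi_0=\eta_\mu-\eta_0$, and we have just shown that $\eta_\mu(0)\ge\eta_0(0)>0$. As $\eta_0(\ell)<0$, Sturm separation with $Q'$ shows that $\eta_0$ has exactly one zero $x_0$ in $(0,\ell)$. On $[0,x_0)$, the identity $(\eta_0^2(\eta_\mu/\eta_0)')'=\mu\eta_0\eta_\mu$ shows that $\eta_\mu/\eta_0$ is nondecreasing. So $\hat\psi_0\ge0$ on $[0,x_0]$. On $[x_0,\ell]$ we have $(\cH+\mu)\hat\psi_0=-\mu\eta_0\ge0$, and the maximum principle applies.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:lin}.} We first prove the estimate, which implies uniqueness. If $M(w)<\infty$, then \eqref{term} holds with $N=\infty$. By Proposition \ref{prop:M} and \eqref{zeta}, it suffices to exclude a sequence of solutions of \eqref{lin} with
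\[
\|f\|_F\to0,\qquad|h|+\|w_0/\phi\|_\infty+\|w_1/\phi\|_\infty=1,\qquad M(w)\ls1 .
\]
If $k$ is bounded, we pass to a subsequence along which $k$, $h$ and each $w_j$ converge. The limit of $w+h^+\zeta^++h^-\zeta^-$ is nonzero and is bounded by $CW^0$. This contradicts Lemma \ref{lem:low}.

Let $|k|\to\infty$. Then $|h|\gtrsim1$ by Lemma \ref{lem:fwd}. Write
\[
w+h^+\zeta^++h^-\zeta^-=h_e\psi^e+h_o\psi^o+w^f,
\]
where $\psi^e,\psi^o$ are the two solutions of Lemma \ref{lem:high}, and $w^f$ is the fluctuation with $\cL_kw^f=f$. The boundary values give $|h_e|+|h_o|\approx|h|$.

Fix $K\ge1$, let $\tau:=1/(K\ka^2)$, and evaluate the series at $(\pm\sqrt\tau,-\tau)$. There $\zeta^\pm=0$, $\phi\ls1$ and $(n\tau)^{-1}=K\log\ka$. Lemma \ref{lem:fwd} gives $w^f=o(1)(n\tau)^{-2}$. From $M(w)\ls1$ we get
\[
|w|\ls\sum_j\big(\theta_j+\ka^2n^{-2}(1+j\tau)\big)e^{-j\tau}\ls K^{-1}(n\tau)^{-2}.
\]
By Lemma \ref{lem:high}, $|\psi^e|,|\psi^o|\gtrsim K^{-1/2}(n\tau)^{-2}$. Taking even and odd parts, we obtain $|h|\ls K^{-1/2}+o(1)$. For large $K$ this is a contradiction.

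For existence, fix $k$ and $f$, and let $2\le N<\infty$. Consider the equations
\[
(\cL_k(w+h^+\zeta^++h^-\zeta^-))_j=cf_j,\qquad j\le N,
\]
together with \eqref{term}, for the unknowns $w_0,\dots,w_N$, $h\in\R^2$ and $c\in\R$. This is a homogeneous Fredholm system of index one, so it has a nonzero solution. By Proposition \ref{prop:M} we can normalize it by $|c|+|h|+\|w_0/\phi\|_\infty+\|w_1/\phi\|_\infty=1$, and then $M_N(w)$ is bounded independently of $N$. Letting $N\to\infty$ along a subsequence, we get a nonzero triple $(w,h,c)$ solving the equations for all $j$, with $M(w)<\infty$. By the estimate already proved, $c\ne0$. Dividing by $c$ completes the proof. \hfill$\square$

\section*{Appendix: Computations with the Weights}

We prove Lemma \ref{lem:W}. We use the following elementary facts. For all $j$, $\theta_j\gtrsim(j+1)^{-5/2}$, and $\sum_j\theta_j\ls1$. For $j\le n$, $W_j\approx\theta_j\gtrsim1/n$. For $j\ge n$,
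\begin{equation}\label{A1}
j\theta_j\approx(n/j)^{3/2},\qquad\sigma_j\gtrsim(n/j)^{1/2},\qquad jV_j\gtrsim(j/n)^{1/2}.
\end{equation}
With $\varrho_j:=b_j^{1/2}\min(z,1)\ge b_j^{3/2}$, we have $V_j/(1+z)\ls\varrho_j$, because $\ka^2n^{-2}\log^{3/2}\ka\ls1$.

For $i\le j$, the ratio of the minima in $V_i$ and $V_j$ is at most $\lra{y_i}^2/\lra{y_j}^2\le(1+z_i)/(1+z_j)$. Also $\sigma_i/\sigma_j\le(b_i/b_j)^{3/2}$ and $\sum_{i\le j}b_i^{3/2}\ls jb_j^{3/2}$ for $j\ge1$. Hence
\begin{equation}\label{A2}
\sum_{i\le j}W_i\ls1+\frac{jV_j}{1+z}\ls j\varrho_j\qquad(j\ge1).
\end{equation}
Each of the sequences $W$, $W^0$ and $(1+z_j)^{-5}$ changes by a bounded factor on $[j/2,j]$. If $g$ is one of them, then
\begin{equation}\label{A3}
(g*W)_j\ls W_j\sum_{i\le j}g_i+g_j\sum_{i\le j}W_i .
\end{equation}

\paragraph{(a)} The logarithms of $n$, $\theta_j$, $\sigma_j$ and $V_j$ (for $j\ge1$) are uniformly Lipschitz functions of $\log\ka$. This property passes to sums with positive coefficients.

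\paragraph{(b)} The first relation follows from $\min(j,9\lra y^2)\approx\lra y^2$ for $j\ge1$. It gives $W_i^0\gtrsim b_j^{3/2}(1+z_j)^{-4}$ for $i\le j$. Hence $F_j^0\ge(W^0*W^0)_j\gtrsim(j+1)b_j^3(1+z)^{-8}$. Now use \eqref{U1} with $r=9$, and $|x|\ls(b_j(j+1))^{-1/2}z^{1/2}$.

\paragraph{(c)} Here $z\approx(j+1)b_j$. So $U_j$, $W_j^0$ and $V_j(1+z)^{-4}$ are all $\ls(j+1)^{-5/2}\ls\theta_j$. Thus $W_j\approx\theta_j$, and \eqref{A3} gives $(U*W)_j\ls(W^0*W)_j\ls\theta_j$. Hence $F_j\approx(j+\ka)\theta_j$. Treating $j\le n$ and $j\ge n$ separately, we see that this is $\gtrsim\ka(j+1)^{-3/2}\approx\ka F_j^0$.

\paragraph{(d)} Since $z_i\ge(i/j)z_j$ for $i\le j$, we have $\sum_{i\le j}(1+z_i)^{-5}\ls j/(1+z)$. By \eqref{A1} and \eqref{A2}, $\sum_{i\le j}W_i\ls jV_j$. So \eqref{U1} and \eqref{A3} give the bound on $U*W$.

Next, $W_j^0\ls j^{-5/2}+\varrho_j(1+z)^{-3}$. So \eqref{A2} and \eqref{A3} give $(W^0*W)_j\ls\varrho_j(jW_j+(1+z)^{-3})$. By \eqref{A1} and Young's inequality,
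\[
jW_j\gtrsim(n/j)^{3/2}+(j/n)^{1/2}(1+z)^{-4}\gtrsim(1+z)^{-3}.
\]
Therefore
\begin{equation}\label{A4}
F_j\ls(j\varrho_j+j|x|+\sqrt j+\ka)W_j\ls jW_j .
\end{equation}
In the middle expression, the part $\theta_j$ of $W_j$ contributes $\ls j\theta_j\ls j/n$. The other part contributes $\ls jn^{-2}(jb_j^{1/2}+\sqrt{j/b_j}+\ka)$. This gives the last bound in (d).

\paragraph{(e)} We have $V_j\le\nu_j\lra y^2$ and $j\theta_j\ls1\ls j\nu_j$. So the first bound follows from \eqref{A2}. The second follows from \eqref{A4}, since $\varrho_j\le b_j\lra y$ and $j|x|+\sqrt j+\ka\ls\sqrt j\lra y$.

\paragraph{(f)} For $j\ge n$ use (d). For $j\le n$ both convolutions are $\ls\sum_i\theta_i\ls1\ls\ka^2\theta_j$. \hfill$\square$

\end{document}
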